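\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dis}{dis}

\begin{document}

\title[One source and one receiver]{Inverse problem with one point source
and one point receiver on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
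We study the recovery of a closed Riemannian manifold $(M,g)$ from one scalar
function of time, $\Lambda_{s,r}$, the wave that is emitted by an impulse at a
point $s$ and recorded at a point $r$. We prove that for every smooth
negatively curved $(M,g)$, of any dimension, and for a residual set of pairs
$(s,r)$, the function $\Lambda_{s,r}$ determines $(M,g)$ up to isometry among
all closed negatively curved manifolds. The metric need not be generic,
analytic or pinched, nothing is known a priori near $s$ or $r$, and no lower
bound for the eigenfunctions is assumed. In every dimension we give
non-isometric manifolds with the same data, so some pairs have to be excluded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge2$. All
closed manifolds in this paper are connected. An impulse at a point $s\in M$
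generates the solution $u^s$ of
\begin{equation*}
\begin{cases}
(\partial_t^2-\Delta_g)u=0, & \text{in }(0,\infty)\times M;\\
u|_{t=0}=0,\quad \partial_tu|_{t=0}=\delta_s, & \text{in }M.
\end{cases}
\end{equation*}
A receiver at a point $r\in M$ records the distribution
\begin{equation}\label{trace}
\Lambda_{s,r}(t)=u^s(t,r)=\sum_\lambda
\frac{\sin(t\sqrt\lambda)}{\sqrt\lambda}\,E_\lambda(s,r),\qquad t>0.
\end{equation}
Here $E_\lambda$ is the integral kernel of the orthogonal projection onto
$\ker(\Delta_g+\lambda)$. We ask whether $\Lambda_{s,r}$ alone, that is, a
single seismogram, determines $(M,g)$.

In the usual form of the problem, the sources and the receivers fill open sets
$\cS$ and $\cR$. If $\cS=\cR$, the boundary control method
\cite{Belishev,BK} gives uniqueness; see \cite{HLOS}. Disjoint subsets of the
boundary were treated by Lassas and Oksanen \cite{LO}. On closed manifolds,
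Lassas, Nursultanov, Oksanen and Ylinen \cite{LNOY} proved uniqueness for
disjoint sets when all normalized eigenfunctions satisfy
\begin{equation}\label{C}
\tag{C} 1\le C_0\|\phi_j\|_{L^2(\cS)}.
\end{equation}
Their main examples are the Anosov surfaces, where \eqref{C} holds for every
$\cS$ by \cite{DJN}. To our knowledge, the corresponding bound is open for
variable negative curvature in dimensions $n\ge3$; see the survey
\cite{Nonnenmacher}. Recently Ylinen \cite{Ylinen} replaced \eqref{C} by a
subexponential bound, and showed that uniqueness fails for general manifolds.

There are also results with fewer sources, for instance one specially designed
source \cite{HLO} or uncontrolled point sources \cite{ISTU}, but they use a
continuum of receivers. At the other extreme, the eigenvalues alone do not
determine a negatively curved manifold \cite{Vigneras,Sunada}. Wyman and Xi
\cite{WX} asked whether the numbers $E_\lambda(s,s)$ determine the point $s$ on
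a known manifold.

\subsection{Main result}
We show that in negative curvature both open sets can be shrunk to points, in
every dimension and without \eqref{C}. Recall that a set is residual if it
contains a countable intersection of open dense sets.

\begin{theorem}\label{main}
Let $(M,g)$ be a smooth closed manifold of negative sectional curvature and
dimension $n\ge2$. There is a residual set $\mathcal G\subset M\times M$ such
that $\Lambda_{s,r}$ determines $(M,g)$ up to isometry for each
$(s,r)\in\mathcal G$.

In detail, let $(s,r)\in\mathcal G$, let $(N,h)$ be any smooth closed manifold
of negative sectional curvature, and let $x,y\in N$. If
\[
\Lambda^{M}_{s,r}=\Lambda^{N}_{x,y}\qquad\text{on }(0,\infty),
\]
then there is an isometry of $(M,g)$ onto $(N,h)$ that maps $\{s,r\}$ onto
$\{x,y\}$.
\end{theorem}

The order of the two points cannot be recovered, because
$\Lambda_{s,r}=\Lambda_{r,s}$. The data are equivalent to the numbers
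$E_\lambda(s,r)$, and hence to the heat kernel between $s$ and $r$ on any
interval of times. Every product $\cS\times\cR$ of non-empty open sets contains
pairs from $\mathcal G$. Example \ref{example} shows that the theorem is false
for some pairs. We do not prove that the exceptional pairs have measure zero.

The last step of the proof is a uniqueness statement for open sets. We need it
for a comparison metric of finite smoothness, and with no bound that is valid
for all the eigenfunctions, so we cannot quote \cite{LNOY,Ylinen}.

\begin{proposition}\label{open}
Let $(M,g)$ be a smooth closed manifold with ergodic geodesic flow, and let $N$
be a closed manifold with a $C^5$ metric $h$. Let $\Phi$ and $\Psi$ be
isometries of non-empty open sets $\cS,\cR\subset M$ onto open subsets of $N$.
If
\[
E^M_\lambda(s,r)=E^N_\lambda(\Phi(s),\Psi(r)),
\qquad s\in\cS,\ r\in\cR,\ \lambda\ge0,
\]
then $\Phi$ and $\Psi$ are restrictions of one isometry of $M$ onto $N$.
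\end{proposition}

\subsection{Outline of the paper}
The singularities of $\Lambda_{s,r}$ give the lengths of the geodesics from $s$
to $r$, but not their homotopy classes. Suppose that Theorem \ref{main} fails.
By Baire's theorem, every pair in some open set then has a non-isometric
competitor from a fixed compact family. We show that the competitor can be
followed continuously along many paths of pairs, and that its metric cannot
change along them. This produces a single competitor for open sets of sources
and receivers, which Proposition \ref{open} rules out.

In Section \ref{S2} we construct paths along which only an exponentially small
proportion of the lengths nearly coincide. In Section \ref{S3} we show that the
remaining lengths up to $L$ control all the others with an error
$O(e^{-2\kappa L})$, for any prescribed $\kappa$. Section \ref{S4} proves
Proposition \ref{open}, and Section \ref{S5} proves Theorem \ref{main}.

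Section \ref{S3} relies on the gauge, the X-ray estimate and the interpolation
argument of Guillarmou and Lefeuvre \cite{GL}. Global marked length spectrum
rigidity is not used. Lemma \ref{livsic} is a finite Liv\v sic theorem for
arcs; compare \cite{GoL}. Exponential separation of lengths of closed geodesics
was studied in \cite{DJ}. To the best of our recollection, it is combined with
an exponentially accurate finite Liv\v sic theorem in recent work of DeWitt,
Durham, Marshall Reber and O'Hare, which we do not use. That a continuous
deformation cannot change a discrete set of lengths is the idea behind
\cite{GK}. Section \ref{S4} follows \cite{LO,HLOS,LNOY,Ylinen} in comparing
eigenspaces and inclusions of balls, and its analytic lemma is a qualitative
form of the estimates in \cite{LL,BKL}.

Throughout, $c$ and $C$ denote positive constants that may change from line to
line.

\section{Travel times: generic and exceptional pairs}\label{S2}

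In this section $(M,g)$ is closed and negatively curved, $\widehat M$ is its
universal cover, and $\Gamma$ is the deck group. Let $J(x,y)$ be the volume
density at $y\in\widehat M$ in polar coordinates centred at $x$, so that
$dV(y)=J(x,y)\,dt\,dv$ for $y=\exp_x(tv)$. For $p=(s,r)\in\widehat M^2$ with
$s\notin\Gamma r$, and for $\gamma\in\Gamma$, put
\[
\ell_\gamma(p)=d(s,\gamma r),\qquad J_\gamma(p)=J(s,\gamma r),\qquad
d\ell_\gamma(p)=(v_\gamma,w_\gamma).
\]
Thus $v_\gamma$ and $w_\gamma$ are unit covectors at $s$ and $r$. We use the
following standard facts; see \cite{BH,PPS}.

\begin{itemize}
\item[(G1)] The Hessian of $d$ is bounded where $d\ge c$. Let $L\ge1$. A ball
of radius $L$ contains at most $e^{CL}$ points of an orbit, and $\exp_x$ is
$e^{CL}$-Lipschitz on the ball of radius $L$. A ball of bounded radius at
distance $L$ is seen under an angle $O(e^{-cL})$. A geodesic segment that
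passes within a bounded distance of two points at distance $L$ passes within
$O(e^{-cL})$ of their midpoint. A broken geodesic with long sides and angles at
least $\pi/2$ stays within a bounded distance of the segment joining its ends.

\item[(G2)] $J$ is symmetric, and the following hold when the distances
between the arguments are at least $1$. We have $J\le e^{Cd}$. Moving an
argument by a bounded amount changes $J$ by a bounded factor. If $z$ is within
a bounded distance of the segment $[x,y]$, then $J(x,y)\asymp J(x,z)J(z,y)$.

\item[(G3)] For all unit covectors $v$ at $s$ and $w$ at $r$, there are
$\gamma_j\in\Gamma$ with $\ell_{\gamma_j}(p)\to\infty$ and
$d\ell_{\gamma_j}(p)\to(v,w)$. For every such sequence,
\[
\ell_{\gamma_j}(s',r')-\ell_{\gamma_j}(s,r)\to b_v(s')+b_w(r').
\]
Here $b_v$ is the Busemann function with $b_v(s)=0$ and $db_v(s)=v$. As $v$
varies, $b_v(s')-b_v(s'')$ has the range $[-d(s',s''),d(s',s'')]$.
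\end{itemize}
Fact (G2) is the bounded distortion property of the unstable Jacobian. Fact
(G3) follows from the density of closed geodesics, by taking high powers. It
holds also for $C^5$ metrics.

\subsection{The singularities of the data}
We first read off the lengths and the amplitudes.

\begin{lemma}\label{sing}
The distribution $\Lambda_{s,r}$ determines the numbers $E_\lambda(s,r)$, the
dimension $n$, and whether $s=r$. If $s\ne r$ and $p$ is a lift of $(s,r)$, it
determines the measure
\[
\mathfrak a(p)=\sum_{\gamma\in\Gamma}J_\gamma(p)^{-1/2}\,\delta_{\ell_\gamma(p)}.
\]
\end{lemma}

\begin{proof}
The series \eqref{trace} is an odd tempered distribution on $\R$ whose Fourier
transform has discrete support. If two such series agree for $t>0$, the Fourier
transform of their difference is also a polynomial, so it vanishes. This gives
$E_\lambda(s,r)$, and with it the heat kernel, which is unbounded as $t\to0$
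exactly when $s=r$.

Next, $\Lambda_{s,r}$ is the locally finite sum over $\gamma$ of the wave
kernels of $\widehat M$ at $(s,\gamma r)$. By the Hadamard parametrix
\cite{Berard}, such a kernel is singular for $t>0$ only at $t=\ell_\gamma$. Its
leading singularity is
$c_nJ_\gamma^{-1/2}\chi_+^{-(n-1)/2}(t-\ell_\gamma)$, where $c_n>0$ and
$\chi_+^a$ is the usual homogeneous distribution of degree $a$. Terms with
equal lengths cannot cancel. Hence the orders, positions and leading
coefficients of the singularities give $n$ and $\mathfrak a(p)$.
\end{proof}

The following covering construction, in the spirit of \cite{Sunada}, gives
exceptional pairs.

\begin{example}\label{example}
In every dimension $n\ge2$ there is a closed hyperbolic manifold
$M_0=\Gamma\backslash\widehat M$ with first Betti number at least two
\cite{Millson}. Choose a surjective homomorphism
$(a,b):\Gamma\to\Z/4\times\Z/2$. After a small generic perturbation of the
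metric, the isometry group of $\widehat M$ is $\Gamma$; see \cite{Sunada}. The
homomorphisms $\chi_1=a$ and $\chi_2=a+2b$ onto $\Z/4$ have different kernels.
These are normal subgroups, so they are not conjugate, and the manifolds
$M_i=\ker\chi_i\backslash\widehat M$ are not isometric.

Fix $o\in\widehat M$. Let $s_i\in M_i$ be the image of $o$, and let $r_i$ be
the image of the points $\gamma o$ with $\chi_i(\gamma)=1$. The wave kernel
$W$ of $\widehat M$ satisfies $W(t,o,\gamma o)=W(t,o,\gamma^{-1}o)$. Therefore
\[
\Lambda^{M_i}_{s_i,r_i}(t)=\sum_{\chi_i(\gamma)=1}W(t,o,\gamma o)
=\frac12\sum_{a(\gamma)\text{ odd}}W(t,o,\gamma o),
\]
which does not depend on $i$.
\end{example}

\subsection{Near coincidences of travel times}\label{S22}
Fix a product $Q=Q_1\times Q_2$ of closed coordinate balls in $\widehat M$ with
$Q_1\cap\Gamma Q_2=\emptyset$. Segments, distances and measures in $Q$ refer to
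the coordinates. A \emph{slice} is a subset of a product on which one of the
two points is fixed. By (G1), the functions $\ell_\gamma$ are bounded in
$C^2(Q)$ up to additive constants, uniformly in $\gamma$.

Below, $L$ is a large integer. Orbits are uniformly discrete, so (G1) gives,
for $\gamma\ne\gamma'$,
\begin{equation}\label{sep}
\ell_\gamma\le 2L,\quad |\ell_\gamma-\ell_{\gamma'}|\le c
\quad\Longrightarrow\quad
|v_\gamma-v_{\gamma'}|\ge e^{-CL},\quad |w_\gamma-w_{\gamma'}|\ge e^{-CL}.
\end{equation}
In particular the sets $\{\ell_\gamma=\ell_{\gamma'}\}$ are smooth
hypersurfaces. We call them \emph{walls}.

\begin{definition}
Let $\kappa>\kappa_1\ge1$. We say that $\gamma'\ne\gamma$ is an
\emph{$L$-partner} of $\gamma$ at $p$ if
\[
\ell_\gamma(p)<L+1,\qquad |\ell_\gamma(p)-\ell_{\gamma'}(p)|<e^{-\kappa L}.
\]
Let $W_L$ be the set of $p\in Q$ at which some element has an $L$-partner. Let
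$X_L\subset W_L$ be the set of $p$ at which there are $\gamma_1,\gamma_2$ with
$L$-partners $\gamma_1',\gamma_2'$ such that
\[
|d(\ell_{\gamma_1}-\ell_{\gamma_1'})\wedge d(\ell_{\gamma_2}-\ell_{\gamma_2'})|
>e^{-\kappa_1L}.
\]
\end{definition}

Both sets are open in $Q$. A path in general has to cross $W_L$, but it can
avoid $X_L$, which behaves like a set of codimension two. Outside $X_L$ the
coincidences are rare:

\begin{lemma}\label{rare}
There are $\kappa_1\ge1$ and $\beta>0$ such that the following holds for every
$\kappa>\kappa_1$, all large $L$ and all $p\in Q\setminus X_L$. Each $\gamma$
has at most one $L$-partner at $p$, and
\[
\sum\bigl\{J_\gamma(p)^{-1}:\ L/2\le\ell_\gamma(p)\le L,\
\gamma\text{ has an $L$-partner at }p\bigr\}\le e^{-2\beta L}.
\]
\end{lemma}

\begin{proof}
We may assume that $p\in W_L$. Fix one pair of partners, and let
$\nu=(\nu_1,\nu_2)$ be the differential of the difference of their lengths. By
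\eqref{sep}, $e^{-CL}\le|\nu_i|\le2$. We write $\mathcal O$ for any quantity of
size $O(e^{(C-\kappa_1)L})$, with $C$ independent of $\kappa_1$ and $\kappa$.

Let $\gamma'$ be a partner of $\gamma$. As $p\notin X_L$, there is $\tau\in\R$
with
\[
v_\gamma-v_{\gamma'}=\tau\nu_1+\mathcal O,\qquad
w_\gamma-w_{\gamma'}=\tau\nu_2+\mathcal O.
\]
By \eqref{sep}, $|\tau|\ge e^{-CL}$ if $\kappa_1$ is large. Unit covectors
satisfy $2v\cdot(v-v')=|v-v'|^2$, and so
\[
\frac{2v_\gamma\cdot\nu_1}{|\nu_1|^2}=\tau+\mathcal O,\qquad
\frac{2w_\gamma\cdot\nu_2}{|\nu_2|^2}=\tau+\mathcal O.
\]
Thus $v_\gamma$ determines $v_{\gamma'}$ up to $\mathcal O$, and for large
$\kappa_1$ the partner is unique by \eqref{sep}. Subtracting the two equations
gives
\begin{equation}\label{plane}
|v_\gamma\cdot a-w_\gamma\cdot b|\le e^{-L},
\end{equation}
where $a$ and $b$ depend only on $\nu$, and $\max(|a|,|b|)=1$. By symmetry we
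assume that $|a|=1$.

Fix $o\in\widehat M$. If $L/2\le\ell_\gamma\le L$, write
$\gamma=\gamma_1\gamma_2$, where $\gamma_1o$ is within a bounded distance of
the midpoint of $[s,\gamma r]$. By (G2),
\[
J_\gamma\asymp J(s,\gamma_1o)\,J(r,\gamma_2^{-1}o).
\]
By (G1), $\gamma_2$ determines $w_\gamma$, and $\gamma_1$ determines
$v_\gamma$, up to $O(e^{-cL})$. For fixed $\gamma_2$, \eqref{plane} therefore
confines the directions from $s$ to the unit ball around $\gamma_1o$ to a slab
of width $O(e^{-cL})$. The slab has spherical measure $O(e^{-cL/2})$.
Integrating $J(s,\cdot)^{-1}dV=dt\,dv$ over small disjoint balls around the
points $\gamma_1o$, we find that the sum of $J(s,\gamma_1o)^{-1}$ over these
$\gamma_1$ is $O(Le^{-cL/2})$. In the same way, the sum of
$J(r,\gamma_2^{-1}o)^{-1}$ over all the $\gamma_2$ that occur is $O(L)$. The
claim follows.
\end{proof}

We fix $\kappa_1$ and $\beta$, and construct a compact set that avoids the sets
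$X_L$ and contains many segments.

\begin{lemma}\label{paths}
The number $\kappa$ can be chosen so that the following holds. For every
non-empty open set $O$ in the interior of $Q$ and all large $L_0$, there is a
non-empty compact set $\Sigma\subset\overline O$, disjoint from $W_{L_0}$ and
from $X_L$ for $L\ge L_0$, with this property. Every non-empty relatively open
set $V\subset\Sigma$ contains a point $p_0$ for which there are arbitrarily
small products of open balls $\cS\times\cR$, and Borel sets $Z$ with
$p_0\in Z\subset\cS\times\cR$, such that
\begin{itemize}
\item[(i)] $Z$ meets every slice of $\cS\times\cR$ in a set of positive
measure;
\item[(ii)] for each $p\in Z$, more than half of the points
$p'\in\cS\times\cR$, in measure, give a segment $[p,p']$ that lies in $V$, has
its ends on no wall, and is transversal to all walls.
\end{itemize}
\end{lemma}

\begin{proof}
We start with an elementary estimate. Let $F$ be an $\R^m$-valued function on
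$Q$, or on a slice of $Q$, with bounded first and second derivatives. The set
where $|F|\le\epsilon$ and all $m$ singular values of $dF$ are at least
$\sigma$ has measure $O((\epsilon/\sigma^2)^m)$. Indeed, on a cube of side
$c\sigma$ that meets this set, $F$ expands distances at least by the factor
$\sigma/2$ along a family of parallel $m$-planes. So the set fills a fraction
$O((\epsilon/\sigma^2)^m)$ of the cube.

Only $e^{CL}$ pairs and quadruples enter the definitions of $W_L$ and $X_L$.
Taking $m=1$ and using \eqref{sep}, and then taking $m=2$, we obtain
\begin{align}
\bigl|\{\dist(\cdot,W_L)\le\zeta\}\cap\text{slice}\bigr|&\le e^{C_1L}\zeta,
\qquad \zeta\ge e^{-\kappa L},\label{m1}\\
\bigl|\{\dist(\cdot,X_L)\le e^{-\kappa L}\}\bigr|&\le e^{(C_1-2\kappa)L},
\label{m2}
\end{align}
for large $L$, with $C_1$ independent of $\kappa$. Put
\[
\kappa_2=C_1+1,\qquad \kappa_3=2n\kappa_2+C_1,\qquad
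\kappa=(2n+1)\kappa_3+C_1+\kappa_1.
\]

Suppose that $\dist(p,W_L)\ge e^{-\kappa_3L}$. A segment from $p$ that meets
$\overline{X_L}$ contains an interval of length $e^{-\kappa L}$ that lies in
the set \eqref{m2}, at distance at least $e^{-\kappa_3L}/2$ from $p$. Polar
coordinates at $p$ give
\begin{equation}\label{m3}
\bigl|\{p'\in Q:\ [p,p']\cap\overline{X_L}\ne\emptyset\}\bigr|
\le Ce^{(C_1-\kappa+2n\kappa_3)L}\le Ce^{-\kappa_3L}.
\end{equation}

Set
\[
\Sigma_0=O\setminus\Bigl(\overline{W_{L_0}}\cup\bigcup_{L\ge L_0}\overline{X_L}\Bigr).
\]
By \eqref{m1}, $\Sigma_0$ has positive measure for large $L_0$. Let $\Sigma$ be
the support of the restriction of the Lebesgue measure to $\Sigma_0$. It is
disjoint from the open sets $W_{L_0}$ and $X_L$, and $\Sigma_0\setminus\Sigma$
is a null set.

Let $V=\Sigma\cap V_0$ be non-empty, with $V_0$ open. Then $V\cap\Sigma_0$ has
positive measure. By \eqref{m1} and the Borel--Cantelli lemma, it contains a
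point $p_0$ with $\dist(p_0,W_L)\ge e^{-\kappa_2L}$ for all large $L$. For a
large integer $L_1$, let $\cS\times\cR$ be the product of the balls of radius
$\varrho=e^{-\kappa_2L_1}/4$ centred at $p_0$. It lies in $V_0\cap O$, and it
meets neither $\overline{W_{L_0}}$ nor $\overline{X_L}$ for $L_0\le L\le L_1$.
Define
\[
Z=\{p\in\cS\times\cR:\ \dist(p,W_L)\ge e^{-\kappa_3L}\text{ for all }L\ge L_1\}.
\]
By \eqref{m1}, the complement of $Z$ has measure $o(\varrho^n)$ in each slice
of $\cS\times\cR$ as $L_1\to\infty$. This gives (i).

Let $p\in Z$, and note that $p$ lies on no wall. By \eqref{m3},
$[p,p']\subset\Sigma_0$ for all $p'\in\cS\times\cR$ outside a set of measure
$o(\varrho^{2n})$. For almost every such $p'$, the points $p+t(p'-p)$ with
rational $t\in(0,1]$ belong to $\Sigma$. Then $[p,p']\subset V$, because
$\Sigma$ is closed. Finally, almost every $p'$ lies on no wall. Almost every
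segment from $p$ is transversal to the walls, by Sard's theorem for their
radial projections from $p$. This gives (ii).
\end{proof}

\section{Testing equality of travel times of nearby metrics}\label{S3}

In this section $N$ is a closed manifold with universal cover $\widehat N$ and
deck group $\Gamma$. Norms refer to a fixed background metric. A
\emph{configuration} is a triple $\xi=(h,x,y)$, where $h$ is a negatively
curved metric on $N$ and $x,y\in\widehat N$ satisfy $x\notin\Gamma y$. We
define $\ell_\alpha(\xi)$, $J_\alpha(\xi)$ for $\alpha\in\Gamma$, and
$\mathfrak a(\xi)$, as before. The closed geodesic in the class of
$\alpha\ne1$ has the length
\begin{equation}\label{stable}
\mathcal L_\alpha(h)=\lim_{m\to\infty}\ell_{\alpha^m}(\xi)/m.
\end{equation}
We compare two configurations by means of
\[
\Theta(\xi,\xi')=\sup_\alpha
\frac{|\ell_\alpha(\xi')-\ell_\alpha(\xi)|}{1+\ell_\alpha(\xi)},\qquad
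\mathfrak m(h,h')=\sup_{\alpha\ne1}
\Bigl|\frac{\mathcal L_\alpha(h')}{\mathcal L_\alpha(h)}-1\Bigr|.
\]
Numbers $\beta,\kappa>0$ and a smooth configuration $\xi=(h,x,y)$ are fixed,
and constants may depend on them. A finite set $B\subset\Gamma$ is called
\emph{$L$-thin} if $\sum_{\alpha\in B}J_\alpha(\xi)^{-1}<e^{-\beta L}$.

\subsection{Linearization}
Let $f$ be a symmetric $2$-tensor on $N$. We write $I_f(z,z')$ for the integral
of $f(\dot\sigma,\dot\sigma)$ over the unit speed $h$-geodesic $\sigma$ from
$z$ to $z'$ in $\widehat N$. Let $\|f\|_X$ be the supremum of the absolute
values of the averages of $f(\dot\sigma,\dot\sigma)$ over closed geodesics. We
quote two results from \cite{GL}; for the second see also \cite{GoL}.

\begin{itemize}
\item[(R1)] Let $k\ge3$ and $\epsilon>0$. If $h'$ is close enough to $h$ in
$C^{k+1}$, there is a $C^{k+1}$ diffeomorphism $\psi$, $\epsilon$-close to the
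identity, such that $f=\psi^*h'-h$ is divergence free with respect to $h$ and
$\|f\|_{C^k}<\epsilon$.
\item[(R2)] There are $C>0$ and $\tau\in(0,1)$ such that
$\|f\|_{C^0}\le C\|f\|_X^\tau\|f\|_{C^1}^{1-\tau}$ for all divergence free
$f\in C^1$.
\end{itemize}
In \cite{GL} the left side of (R2) is a negative Sobolev norm. Interpolation
with $C^1$ gives the form above.

\begin{lemma}\label{linear}
The function $I_f$ is $C\|f\|_{C^1}$-Lipschitz in each variable. If $f\in C^3$
is small in $C^2$, then
\begin{equation}\label{taylor}
\bigl|d_{h+f}-d_h-\tfrac12I_f\bigr|\le C\|f\|_{C^1}^2\,d_h
\quad\text{on }\widehat N^2,
\qquad
\bigl|\mathfrak m(h,h+f)-\tfrac12\|f\|_X\bigr|\le C\|f\|^2_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
Moving an end of a segment along the segment changes $I_f$ at a rate at most
$C\|f\|_{C^0}$. Moving it in a normal direction with unit speed gives a Jacobi
field $Y$ that vanishes at the other end. In negative curvature
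$\int(|Y|+|\nabla Y|)\le C$. This proves the first claim.

Let $\ell=d_h(z,z')$ and $h_t=h+tf$, $0\le t\le1$. Let
$\sigma_t:[0,\ell]\to\widehat N$ be the $h_t$-geodesic from $z$ to $z'$, with
energy $e(t)=d_{h_t}(z,z')^2/\ell$. Put
$P(\sigma)=\int f(\dot\sigma,\dot\sigma)$ and $Y=\partial_t\sigma_t$. Then
$e'=P(\sigma_t)$ and $e''=dP(Y)$. Write $Y=Y^\perp+a\dot\sigma_t$ and
\[
\|Y\|^2=\int\bigl(|Y^\perp|^2+|\nabla Y^\perp|^2+\dot a^2\bigr).
\]
Since $dP(a\dot\sigma_t)=\int\dot af(\dot\sigma_t,\dot\sigma_t)$, we have
$|dP(Y)|\le C\|f\|_{C^1}\ell^{1/2}\|Y\|$. Differentiating the geodesic equation
in $t$ shows that $-dP(Y)$ is the second variation of the $h_t$-energy in the
direction $Y$. This is at least $c\|Y\|^2$, as the curvature is negative. Hence
$|e''|\le C\|f\|_{C^1}^2\ell$, and
\[
d_{h+f}(z,z')^2=\ell^2+\ell I_f(z,z')+O(\|f\|_{C^1}^2\ell^2).
\]
This gives the first estimate in \eqref{taylor}. For the second, take $z$ on
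the $h$-axis of $\alpha$ and $z'=\alpha^mz$, divide by $m\mathcal L_\alpha(h)$,
and let $m\to\infty$.
\end{proof}

\subsection{A finite Liv\v sic theorem with missing arcs}
Next we estimate $\|f\|_X$ by finitely many arcs from $x$ to $y$. A thin set of
arcs may be left out.

\begin{lemma}\label{livsic}
Let $L$ be large, let $B$ be $L$-thin, and let $f\in C^1$. If
$|I_f(x,\alpha y)|\le\epsilon$ for all $\alpha\notin B$ with
$L/2\le\ell_\alpha(\xi)\le L$, then
\[
\|f\|_X\le C\bigl(\epsilon/L+e^{-cL}\|f\|_{C^1}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\sigma:\R\to\widehat N$ be a unit speed lift of a closed geodesic. Put
$T=\theta L$, where $\theta\in(0,1/10)$ is chosen below, and $z_i=\sigma(iT)$.
Consider the two sectors
\[
\{\exp_{z_i}(tv):\ L/3\le t\le L/3+1,\ |v|=1,\
\angle(v,\pm\dot\sigma(iT))\le\pi/4\}.
\]
Let $P_i^-$ be the set of points of $\Gamma x$ within $\operatorname{diam}N$ of
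the backward sector, and let $P_i^+$ be the set of points of $\Gamma y$ within
$\operatorname{diam}N$ of the forward one. By (G2) and integration in polar
coordinates, the sum of $J(z_i,\cdot)^{-1}$ over either set is at least $c$. We
normalize these weights to probability measures.

Let $x'\in P_i^-$ and $y'\in P_j^+$ with $i<j$. By (G1), the segment $[x',y']$
passes within a bounded distance of $z_i,\dots,z_j$. If $j-i\le2$, its length
is in $[L/2,L]$, and (G2) gives
\[
J(z_i,x')^{-1}J(z_j,y')^{-1}\le e^{CT}J(x',y')^{-1}.
\]
Call $(x',y')$ \emph{bad} if it is a translate of $(x,\alpha y)$ with
$\alpha\in B$. At most $CL$ translates of a segment of length at most $L$ pass
within a bounded distance of $z_i$. So for $j-i\in\{1,2\}$, the probability
that independent $x'$ and $y'$ form a bad pair is at most
$CLe^{C\theta L-\beta L}$. We fix $\theta$ so that this is less than $1/10$ for
large $L$.

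We now choose points $x_i\in P_i^-$ and $y_i\in P_i^+$ in the order
\[
y_1,\ x_0,\ y_2,\ x_1,\ y_3,\ x_2,\ \dots
\]
so that no two consecutive ones form a bad pair. Call a point typical if it
forms a bad pair with a random point of the next set with probability less than
$1/2$. By Markov's inequality, the typical points have probability at least
$4/5$. Thus each typical point has a typical successor with which it does not
form a bad pair, and the choice can be made by induction.

For $m\ge1$, the four segments from $x_0$ or $x_{m-1}$ to $y_m$ or $y_{m+1}$
pass within $O(e^{-cT})$ of the midpoint $z$ of $[z_{m-1},z_m]$. By Lemma
\ref{linear}, each of them satisfies
$I_f(x',y')=I_f(x',z)+I_f(z,y')+O(e^{-cT}\|f\|_{C^1})$. Therefore
\[
I_f(x_0,y_{m+1})-I_f(x_0,y_m)=I_f(x_{m-1},y_{m+1})-I_f(x_{m-1},y_m)
+O(e^{-cT}\|f\|_{C^1}).
\]
The two integrals on the right are at most $\epsilon$ in absolute value. We sum
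over $m$, and use the Lipschitz bound to move the ends to $z_0$ and $z_m$. This
gives
\[
|I_f(z_0,z_m)|\le Cm\bigl(\epsilon+e^{-cT}\|f\|_{C^1}\bigr)+CL\|f\|_{C^1}.
\]
It remains to divide by $mT$ and let $m\to\infty$.
\end{proof}

Interpolation improves the rate $c$ to any prescribed one.

\begin{proposition}\label{predict}
There is an integer $K\ge5$ such that the following holds for each smooth
configuration $\xi'=(h',x',y')$ within distance $1/K$ of $\xi$ in
$C^K\times\widehat N^2$.
\begin{itemize}
\item[(i)] There is a diffeomorphism $\psi$ of $\widehat N$ that commutes with
$\Gamma$, moves points by at most $1$, and satisfies
$\|\psi^*h'-h\|_{C^0}\le K\mathfrak m(h,h')^{1/K}$.
\item[(ii)] Let $L\ge K$ and let $B$ be $L$-thin. Suppose that
$|\ell_\alpha(\xi')-\ell_\alpha(\xi)|\le\eta$ for all $\alpha$ with
$\ell_\alpha(\xi)\le K$, and for all $\alpha\notin B$ with
$L/2\le\ell_\alpha(\xi)\le L$. Then
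\[
\Theta(\xi,\xi')\le K\bigl(e^{-2\kappa L}+\eta^{1/K}\bigr).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $c$ be the rate in Lemma \ref{livsic} and $\tau$ the exponent in (R2).
Choose $k\ge3$ with $kc\tau\ge2\kappa$ and $a(1+\tau)>1$, where $a=1-1/k$. For
large $K$ we may apply (R1) with a small $\epsilon$. We lift $\psi$ to
$\widehat N$, and put $\delta=\|f\|_{C^0}$ and $q=(\psi^{-1}x',\psi^{-1}y')$.
The configurations $\xi'$ and $(h+f,q)$ have the same lengths. By
interpolation, $\|f\|_{C^1}\le C\delta^a$. We may assume that $\eta\le1$.

Write $\mathfrak m=\mathfrak m(h,h')$. By \eqref{taylor},
$\|f\|_X\le C(\mathfrak m+\delta^{2a})$. Hence (R2) gives
$\delta\le C\mathfrak m^\tau\delta^{a(1-\tau)}+C\delta^{a(1+\tau)}$. For small
$\epsilon$ the last term is absorbed by the left side, and
\begin{equation}\label{absorb}
\delta\le C\mathfrak m^\tau\delta^{a(1-\tau)}.
\end{equation}
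This proves (i).

By (G3), some $2n$ of the length functions $\ell_\alpha$ of $h$ are coordinates
on $\widehat N^2$ near $(x,y)$. We take $K$ larger than their values at
$(x,y)$. Under the assumption of (ii), it follows that
\begin{equation}\label{q}
\dist(q,(x,y))\le C(\eta+\delta),\qquad\text{and so}\qquad
\Theta(\xi,\xi')\le C(\eta+\delta).
\end{equation}
Choose a diffeomorphism $\psi_1$ of $N$, within $C\dist(q,(x,y))$ of the
identity in $C^4$, whose lift maps $(x,y)$ to $q$. Put
$f_1=\psi_1^*(h+f)-h$. Then $(h+f_1,x,y)$ has the same lengths as $\xi'$, the
tensor $f_1$ is small in $C^2$, and $\|f_1\|_{C^1}\le C(\delta^a+\eta)$. By
\eqref{taylor}, $f_1$ satisfies the assumption of Lemma \ref{livsic} with the
bound $C(\eta+L\|f_1\|_{C^1}^2)$. That lemma and \eqref{taylor} give
\[
\mathfrak m\le C\bigl(\eta+\delta^{2a}+e^{-cL}\delta^a\bigr).
\]
We insert this in \eqref{absorb} and obtain
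\[
\delta\le C\eta^\tau+C\delta^{a(1+\tau)}+Ce^{-c\tau L}\delta^{1-1/k}.
\]
The middle term is absorbed as before, and Young's inequality yields
$\delta\le C(\eta^\tau+e^{-kc\tau L})$. Now (ii) follows from \eqref{q}.
\end{proof}

\section{Disjoint data on manifolds with ergodic geodesic flow}\label{S4}

The aim of this section is Proposition \ref{open}. The data identify the
eigenfunctions of $M$ and $N$ up to unknown factors, and ergodicity bounds
these factors outside a set of indices of density zero. We therefore work with
waves that are orthogonal to the remaining eigenfunctions up to a large
frequency $\Omega$.

\subsection{Unique continuation for low frequencies}
Consider a closed manifold with a $C^5$ metric. By a \emph{family of waves} we
mean solutions $u=u_\Omega$ of $\Box u=(\partial_t^2-\Delta)u=0$, defined for
all times, whose $C^2$ norms grow at most polynomially as $\Omega\to\infty$. A
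quantity is \emph{negligible} if it is $O(e^{-c\Omega})$ for some $c>0$. If $u$
is negligible in $L^2$ on an open set, then by interpolation $u$ and $du$ are
uniformly negligible on its compact subsets.

For $\theta>0$, let $G_\theta=\exp(-D_t^2/(2\theta\Omega))$. This is the
convolution in time with the normalized Gaussian $e^{-\theta\Omega t^2/2}$.

\begin{definition}
The family $u$ is \emph{quiet} at a point $(t,x)$ if $G_\theta u$ is negligible
near that point for some $\theta>0$.
\end{definition}

If $u$ is negligible near a point, then so is $G_\theta u$. The operators
$G_\theta$ form a semigroup in the parameter $1/\theta$. Consequently $u$ and
$G_\theta u$ have the same open set of quiet points, and one $\theta$ serves
for any compact subset of it.

We use Tataru's Carleman estimate \cite{Tataru95,Tataru99} in the following
weakened form. It needs only $C^1$ coefficients; see also \cite{BKL}.
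\begin{itemize}
\item[(T)] Let $\psi$ be $C^3$ near $z_0=(t_0,x_0)$, with $\psi(z_0)=0$ and
$|\partial_t\psi|<|d_x\psi|$ at $z_0$. In local coordinates there are a ball
$\mathcal B$ centred at $z_0$ and a real quadratic polynomial $\varphi$ such
that $\varphi(z_0)=0$ and $\varphi<0$ at the other points of
$\overline{\mathcal B}\cap\{\psi\le0\}$, and there are
$\epsilon,d_0,\tau_0,C>0$ such that
\[
\|e^{-\epsilon D_t^2/2\tau}e^{\tau\varphi}v\|_{L^2}
\le C\|e^{\tau\varphi}\Box v\|_{L^2}+Ce^{-d_0\tau}\|e^{\tau\varphi}v\|_{H^1}
\]
for all $v\in C_0^2(\mathcal B)$ and $\tau\ge\tau_0$.
\end{itemize}

\begin{lemma}\label{local}
Let $\psi$ and $z_0$ be as in {\rm(T)}. If a family of waves $u$ is quiet on
$\{\psi>0\}$ near $z_0$, then it is quiet at $z_0$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(\mathcal B)$ have small support and be equal to $1$
near $z_0$. Choose $\delta\in(0,d_0/5)$ so that the compact set
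\[
(\supp d\chi\cap\{\varphi\ge-4\delta\})\cup(\supp\chi\cap\{\varphi\ge\delta\})
\]
lies in $\{\psi>0\}$. After applying some $G_\theta$, we may assume that $u$
and $du$ are negligible on this set. For $v=\chi u$, the estimate (T) then
gives $c_1>0$ such that
\begin{equation}\label{carl}
\|e^{-\epsilon D_t^2/2\tau}e^{\tau\varphi}v\|_{L^2}\le\Omega^Ce^{-4\delta\tau},
\qquad\tau_0\le\tau\le c_1\Omega.
\end{equation}

Let $\mu=\theta\Omega$ with a new small $\theta$. The constants below do not
depend on $\theta$, and $\Omega$ is large. Put $P=1_{[-\mu,\mu]}(D_t)$, and
consider the entire $L^2$-valued function
\[
H(\tau)=P\bigl(e^{\tau(\varphi+4\delta)}v\bigr).
\]
Clearly $\|H(\tau)\|\le\Omega^Ce^{C\operatorname{Re}\tau}$ for
$\operatorname{Re}\tau\ge0$. We use this bound for $0\le\tau\le\mu$, and
\eqref{carl} for $\mu\le\tau\le c_1\Omega$. It follows that the subharmonic
function $\log\|H\|$ is at most $C\mu$ on $[0,c_1\Omega]$ and on the imaginary
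axis. It is at most $C\Omega$ on the right half of the circle
$|\tau|=c_1\Omega$. In each of the two quarter discs, the harmonic measure of
the arc is $O(|\tau|^2/\Omega^2)$. Therefore
\begin{equation}\label{PL}
\log\|H(\tau)\|\le C_2\mu+C_2|\tau|^2/\Omega,\qquad\operatorname{Re}\tau\ge0,
\end{equation}
where for $|\tau|\ge c_1\Omega$ we used the first bound again.

Put $\nu=\Omega/(4C_2)$. For $|a|\le\delta$, the Gaussian integral gives
\[
P\bigl(e^{-\nu(\varphi-a)^2/2}v\bigr)=(2\pi\nu)^{-1/2}
\int_{\operatorname{Re}\tau=\delta\nu}e^{\tau^2/2\nu-(4\delta+a)\tau}H(\tau)\,|d\tau|.
\]
By \eqref{PL}, the norm of this is $O(e^{C_2\mu-2\delta^2\nu})$, which is
negligible for small $\theta$. So $P(bv)$ is negligible, where
\[
b=\Bigl(\frac{\nu}{2\pi}\Bigr)^{1/2}\int_{-\delta}^\delta e^{-\nu(\varphi-a)^2/2}\,da.
\]
As $0\le b\le1$ and $\|G_\theta(1-P)\|\le e^{-\mu/2}$, also $G_\theta(bv)$ is
negligible in $L^2$. Near $z_0$ the function $u-bv$ is negligible, and hence so
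is $G_\theta(u-bv)$. Thus $u$ is quiet at $z_0$.
\end{proof}

\begin{lemma}\label{cone}
Let $u$ be a family of waves, and let $T$ be less than the injectivity radius.
\begin{itemize}
\item[(i)] If $u$ is quiet on $(-T,T)\times\{y\}$, it is quiet on
$\{0\}\times B(y,T)$.
\item[(ii)] If $u$ is quiet on $\{0\}\times\overline B(y,T)$, it is quiet on
$(-T,T)\times\{y\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $u$ is not quiet at $(0,x)$, where $d(x,y)<T$. Choose $a>1$ and
$\epsilon>0$ with $\epsilon+a\,d(x,y)<T$. On the closed set of points that are
not quiet, the function $\rho=(t^2+\epsilon^2)^{1/2}+a\,d(\cdot,y)$ attains its
minimum at a point $z_0$, and $\rho(z_0)<T$. Under the assumption of (i), $z_0$
is not on $\R\times\{y\}$. Lemma \ref{local} with $\psi=\rho(z_0)-\rho$ now
gives a contradiction. Claim (ii) is the local energy estimate for the solution
$G_\theta u$.
\end{proof}

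\subsection{From the data to inclusions of balls}
Let the assumptions of Proposition \ref{open} hold. A non-zero eigenfunction
cannot vanish on an open set. Hence the functions $E_\lambda^M(s,\cdot)$,
$s\in\cS$, span the eigenspace, and likewise on $N$. The data therefore define
a linear bijection $A$ between the $\lambda$-eigenspaces of $M$ and $N$, for
each $\lambda$, such that $(A\phi)\circ\Psi=\phi$ on $\cR$. By symmetry there
is a bijection $A'$ with $(A'\phi)\circ\Phi=\phi$ on $\cS$. We extend both maps
to finite sums of eigenfunctions.

The singular value decomposition gives real orthonormal eigenbases $\phi_j$ on
$M$ and $\psi_j$ on $N$, with eigenvalues $\omega_j^2$, such that
$A\phi_j=a_j\psi_j$ and $a_j>0$. The identity
$\sum_{\omega_j^2=\lambda}A'\phi_j\otimes A\phi_j=E_\lambda^N$ holds on
$\Phi(\cS)\times\Psi(\cR)$, and thus everywhere. So $A'\phi_j=a_j^{-1}\psi_j$,
and
\[
\|\phi_j\|_{L^2(\cR)}\le a_j\le\|\phi_j\|_{L^2(\cS)}^{-1}.
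\]
By the quantum ergodicity theorem \cite{Shnirelman,CdV,Zelditch}, the measures
$\phi_j^2\,dV$ converge weakly to the normalized volume along a set of indices
of density one. Together with Weyl's law, this gives $C_3>1$ such that
\begin{equation}\label{QE}
\#\mathcal J_\Omega=o(\Omega^n),\qquad
\mathcal J_\Omega=\{j:\ \omega_j\le\Omega,\ a_j\notin[1/C_3,C_3]\}.
\end{equation}

We call an isometry $F$ of an open set $U\subset M$ onto an open subset of $N$
\emph{compatible} if $(A\phi_j)\circ F=\phi_j$ on $U$ for all $j$. For
instance, $\Psi$ is compatible. Fix $\iota>0$ such that $3\iota$ is less than
the injectivity radii of $M$ and $N$.

\begin{lemma}\label{balls}
Let $F:U\to N$ be compatible, $y_0,\dots,y_m\in U$ and $0<t_i<3\iota$. Then
\[
\overline B(Fy_0,t_0)\subset\bigcup_{i=1}^mB(Fy_i,t_i)
\quad\Longrightarrow\quad
B(y_0,t_0)\subset\bigcup_{i=1}^m\overline B(y_i,t_i).
\]
The same holds with the roles of $M$ and $N$ exchanged.
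\end{lemma}

\begin{proof}
Suppose that the first inclusion holds and the second fails. Then some ball
$\overline B(x,4b)\subset B(y_0,t_0)$ meets none of the balls
$\overline B(y_i,t_i)$, $i\ge1$. In the span of the first
$\#\mathcal J_\Omega+1$ Dirichlet eigenfunctions of $B(x,b)$, choose $w_0$ that
is orthogonal to all $\phi_j$, $j\in\mathcal J_\Omega$, with
$\|w_0\|_{L^2}=1$. By \eqref{QE}, $\|dw_0\|_{L^2}=o(\Omega)$. Put
\[
w=\mathsf m(\sqrt{-\Delta})w_0,\qquad
\mathsf m(\omega)=\Bigl(\frac{\sin(3\omega/\Omega)}{3\omega/\Omega}\Bigr)^{\lfloor b\Omega\rfloor}.
\]
The Fourier transform of $\mathsf m$ is supported in $[-3b,3b]$, so
$\supp w\subset\overline B(x,4b)$ by the finite speed of propagation. Let $\Pi$
be the projection onto the frequencies $\omega_j\le\Omega$. Since
$|\mathsf m(\omega)|\le3^{-\lfloor b\Omega\rfloor}$ for $\omega\ge\Omega$, the
function $w-\Pi w$ is negligible in $L^2$. Define
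\[
u=\cos(t\sqrt{-\Delta})\Pi w,\qquad\tilde u=Au.
\]
Only indices with $\omega_j\le\Omega$ and $a_j\le C_3$ occur in $u$. Hence $u$
and $\tilde u$ are families of waves, and $\tilde u(t,Fy)=u(t,y)$ for $y\in U$.

By the finite speed of propagation, $u$ is quiet on $(-t_i,t_i)\times\{y_i\}$
for $i\ge1$. So $\tilde u$ is quiet on $(-t_i,t_i)\times\{Fy_i\}$. By Lemma
\ref{cone}(i) and the assumed inclusion, $\tilde u$ is quiet on
$\{0\}\times\overline B(Fy_0,t_0)$. By Lemma \ref{cone}(ii), it is quiet on
$(-t_0,t_0)\times\{Fy_0\}$. We return to $M$ and apply Lemma \ref{cone}(i)
again, which shows that $u$ is quiet on $\{0\}\times B(y_0,t_0)$. At time zero
it is also quiet outside $\supp w$. Thus, for some $\theta>0$, the function
\[
G_\theta u|_{t=0}=e^{\Delta/(2\theta\Omega)}\,\Pi\,\mathsf m(\sqrt{-\Delta})w_0
\]
is negligible on all of $M$. But at least $3/4$ of the squared norm of $w_0$
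comes from frequencies $\omega\le2\|dw_0\|_{L^2}=o(\Omega)$, where the
multiplier on the right is at least $e^{-o(\Omega)}$. This is a contradiction.
Condition \eqref{QE} is unchanged when $A$ is replaced by $A^{-1}$, so the
argument is symmetric in $M$ and $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
Let $F$ be compatible on a small ball $U$ centred at $y_0$, of radius less than
$\iota$. We extend it to $B(y_0,\iota)$. Let $0<d(x,y_0)<\iota$. There is
$\tilde x\in N$ with
\begin{equation}\label{touch}
d(\tilde x,Fy_0)\le d(x,y_0),\qquad d(\tilde x,Fy)\ge d(x,y)\quad\text{for all }y\in U.
\end{equation}
Indeed, otherwise $\overline B(Fy_0,d(x,y_0))$ is covered by finitely many
non-empty balls $B(Fy_i,d(x,y_i))$. This remains true when the first radius is
slightly increased and the others are slightly decreased. The point $x$ then
contradicts Lemma \ref{balls}.

By symmetry there is $x'\in M$ with
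$d(x',y)\ge d(\tilde x,Fy)\ge d(x,y)$ on $U$, and with equalities at $y_0$. The
functions $d(x',\cdot)$ and $d(x,\cdot)$ have the same value and the same
differential at $y_0$, so $x'=x$. Hence
\begin{equation}\label{dist}
d(\tilde x,Fy)=d(x,y),\qquad y\in U.
\end{equation}
Differentiating at $y_0$ gives $\tilde x=F'(x)$, where
$F'=\exp_{Fy_0}\circ\, dF_{y_0}\circ\exp_{y_0}^{-1}$. This is a diffeomorphism
on $B(y_0,\iota)$ that agrees with $F$ near $y_0$. Differentiating \eqref{dist}
in $x$ shows that the transpose of $dF'_x$ preserves the length of the
covectors in an open subset of the unit sphere. So $F'$ is an isometry. It is
compatible by unique continuation for the eigenvalue equation.

The eigenfunctions separate points on both manifolds. Therefore compatible maps
agree wherever two of them are defined, and together they define an injective
local isometry $F$. Its domain contains $\cR$, and contains the ball of radius
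$\iota$ around each of its points. So the domain is $M$. The image is open and
compact, so it is $N$. Now $A$ is unitary, whence $a_j=1$ and $A'=A$. Thus
$\Phi$ is compatible too, and $F$ extends both $\Phi$ and $\Psi$.
\end{proof}

\section{Reconstruction of the manifold}\label{S5}

We now prove Theorem \ref{main}. Suppose, for a contradiction, that the pairs
for which its conclusion fails form a non-meagre set. The diagonal is nowhere
dense. So the lifts of these pairs form a non-meagre subset of one of countably
many sets $Q$ as in Section \ref{S22}. We fix this $Q$, and the numbers
$\beta$ and $\kappa$ given by Lemmas \ref{rare} and \ref{paths}. Elements of
the deck group of $M$ are denoted by $\gamma$, and those of the deck group of
$N$ by $\alpha$.

\subsection{Reduction to a compact family}
For $p=(s,r)\in Q$ and a configuration $\xi=(h,x,y)$ on $N$, let $\dis(p,\xi)$
be the Gromov--Hausdorff distance between $M$ and $N$ with their unordered
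pairs of marked points. That is, it is the infimum of the distortions of the
correspondences that relate the images of $s,r$ to those of $x,y$, in either
order. It is continuous, and it vanishes exactly when there is an isometry as
in Theorem \ref{main}.

By Lemma \ref{sing}, every competitor has dimension $n$ and distinct marked
points. There are countably many closed manifolds $N$ up to diffeomorphism. For
each $N$ and $K$, consider the smooth configurations for which Proposition
\ref{predict} holds with this $K$. By separability, they are covered by
countably many small balls of $C^{K+1}\times\widehat N^2$. We can therefore
find $N$, $K$, a number $\epsilon_0>0$, and a set $\cA$ of such configurations,
with two properties.
\begin{itemize}
\item[(a)] The closure $\overline\cA$ in $C^K\times\widehat N^2$ is compact,
has diameter at most $1/K$, and consists of configurations.
\item[(b)] The set of $(p,\xi)\in Q\times\cA$ that give the same data $\Lambda$
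and satisfy $\dis(p,\xi)\ge\epsilon_0$ has a non-meagre projection to $Q$.
\end{itemize}
Let $\cM\subset Q\times\overline\cA$ be the closure of the set in (b). Its
projection to $Q$ is compact and non-meagre, so it contains the closure of a
non-empty open set $O$ in the interior of $Q$. Lengths, the densities $J$ and
heat kernels depend continuously on the metric in $C^K$. Hence Lemma \ref{sing}
gives, for all $(p,\xi)\in\cM$,
\begin{equation}\label{match}
\mathfrak a(\xi)=\mathfrak a(p),\qquad
E_\lambda^{(N,h)}(x,y)=E_\lambda^M(s,r)\ \text{ for all }\lambda,\qquad
\dis(p,\xi)\ge\epsilon_0.
\end{equation}

Proposition \ref{predict} passes to the limit as follows.

\begin{lemma}\label{limit}
Let $\xi=(h,x,y)$ and $\xi'=(h',x',y')$ belong to $\overline\cA$.
\begin{itemize}
\item[(i)] If $\sup_\alpha|\ell_\alpha(\xi')-\ell_\alpha(\xi)|<\infty$, there
is an isometry $(\widehat N,h)\to(\widehat N,h')$ that commutes with the deck
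group.
\item[(ii)] Let $L_0$ be large, depending only on $M$, $Q$ and $K$. Let $p$ lie
outside $W_{L_0}$ and outside $X_L$ for all $L\ge L_0$. If $(p,\xi)$ and
$(p,\xi')$ are in $\cM$ and $(1+L_0)\Theta(\xi,\xi')<e^{-\kappa L_0}$, then
$\ell_\alpha(\xi')=\ell_\alpha(\xi)$ for all $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\xi_j,\xi_j'\in\cA$ that converge to $\xi,\xi'$. In case (i),
\eqref{stable} gives $\mathfrak m(h,h')=0$. As the metrics converge uniformly,
$\mathfrak m(h_j,h_j')\to0$. By the Arzel\`a--Ascoli theorem, a subsequence of
the maps in Proposition \ref{predict}(i) converges to the required isometry.

For (ii), put $\Theta=\Theta(\xi,\xi')$. It suffices to prove by induction that
\begin{equation}\label{induction}
(1+L)\Theta<e^{-\kappa L}\qquad\text{for all integers }L\ge L_0.
\end{equation}
Assume this for some $L\ge L_0\ge K$, and let $\ell_\alpha(\xi)\le L$. The
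numbers $\ell_\alpha(\xi)$ and $\ell_\alpha(\xi')$ differ by less than
$e^{-\kappa L}$. By \eqref{match}, both are among the lengths $\ell_\gamma(p)$.
So either they are equal, or $\ell_\alpha(\xi)$ is the length of some $\gamma$
that has an $L$-partner at $p$. If $\ell_\alpha(\xi)\le K$, the second case
cannot occur, because $p\notin W_{L_0}$.

Let $B$ be the set of $\alpha$ for which $\ell_\alpha(\xi)$ lies in $[L/2,L]$
and is the length of some $\gamma$ with an $L$-partner. By Lemma \ref{rare},
each such length $\ell$ belongs to at most two elements $\gamma$, and these
have partners. By \eqref{match},
\[
\sum_{\ell_\alpha(\xi)=\ell}J_\alpha(\xi)^{-1}
\le\Bigl(\sum_{\ell_\alpha(\xi)=\ell}J_\alpha(\xi)^{-1/2}\Bigr)^2
=\Bigl(\sum_{\ell_\gamma(p)=\ell}J_\gamma(p)^{-1/2}\Bigr)^2
\le2\sum_{\ell_\gamma(p)=\ell}J_\gamma(p)^{-1}.
\]
Summing over $\ell$ and using Lemma \ref{rare}, we get
$\sum_{\alpha\in B}J_\alpha(\xi)^{-1}\le2e^{-2\beta L}<e^{-\beta L}$.

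Thus $B$ is $L$-thin for $\xi_j$ when $j$ is large. Proposition
\ref{predict}(ii) applies to $\xi_j,\xi_j'$ with numbers $\eta_j\to0$, since
only finitely many $\alpha$ are involved and the restrictions on their lengths
are closed conditions. It follows that $\Theta\le Ke^{-2\kappa L}$. For large
$L_0$ this implies \eqref{induction} with $L+1$ in place of $L$.
\end{proof}

Fix a large $L_0$, and let $\Sigma\subset\overline O$ be given by Lemma
\ref{paths}. Cover $\overline\cA$ by finitely many compact subsets on each of
which $(1+L_0)\Theta<e^{-\kappa L_0}$. The projections of the corresponding
parts of $\cM$ are finitely many closed sets that cover $\Sigma$. So for one of
the subsets, say $\cA_0$, there is a non-empty relatively open
$V\subset\Sigma$ such that each $p\in V$ has a configuration $\xi_p\in\cA_0$
with $(p,\xi_p)\in\cM$. By Lemma \ref{limit}(ii), the numbers
\[
\tilde\ell_\alpha(p)=\ell_\alpha(\xi_p)
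\]
do not depend on the choice of $\xi_p$. Since $\cM$ and $\cA_0$ are compact,
they are continuous functions of $p\in V$.

\subsection{From one pair of points to open sets}
Let $p_0=(s_0,r_0)\in V$ be given by Lemma \ref{paths}, and write
$\xi_{p_0}=(h,q_0)$. Denote by $\ell^h_\alpha$ the length functions of $h$ on
$\widehat N^2$. The point $p_0$ lies on no wall. So for each $\alpha$ there is
a unique $\gamma(\alpha)$ with $\ell_{\gamma(\alpha)}(p_0)=\ell^h_\alpha(q_0)$,
and by \eqref{match} every $\gamma$ occurs in this way.

Take $\cS\times\cR$ and $Z$ as in Lemma \ref{paths}. The segments in part (ii)
of that lemma will be called \emph{regular}. Each point of $Z$ is joined to
$p_0$ by a path of two regular segments, since two sets of more than half the
measure intersect. Let $Y\supset Z$ be the union of all paths from $p_0$ that
consist of one or two regular segments.

\begin{lemma}\label{const}
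If $\cS\times\cR$ is small enough, there is a $C^1$ map
$\cF:\cS\times\cR\to\widehat N^2$ with $\cF(p_0)=q_0$ such that, for all
$p\in Y$, the configuration $\xi_p$ is isometric to $(h,\cF(p))$ and
\begin{equation}\label{marked}
\ell_\alpha^h(\cF(p))=\ell_{\gamma(\alpha)}(p)\qquad\text{for all }\alpha.
\end{equation}
\end{lemma}

\begin{proof}
On a regular segment, $\tilde\ell_\alpha$ is continuous, and at each point it
equals one of the functions $\ell_\gamma$. Only finitely many of these are
involved, and they cross each other at finitely many points. So
$\tilde\ell_\alpha$ is piecewise equal to them. In particular it is Lipschitz,
with a constant that does not depend on $\alpha$. Writing $\varrho$ for the
diameter of $\cS\times\cR$, we obtain
\begin{equation}\label{bounded}
\sup_\alpha|\tilde\ell_\alpha(p)-\tilde\ell_\alpha(p_0)|\le C\varrho,\qquad p\in Y.
\end{equation}
By Lemma \ref{limit}(i), there is $\cF(p)\in\widehat N^2$ such that $\xi_p$ is
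isometric to $(h,\cF(p))$ and $\tilde\ell_\alpha(p)=\ell^h_\alpha(\cF(p))$ for
all $\alpha$. By (G3) and \eqref{bounded}, $\cF(p)$ is within $C\varrho$ of
$q_0$.

By (G3), some functions $\ell^h_{\alpha_1},\dots,\ell^h_{\alpha_{2n}}$ are
$C^1$ coordinates near $q_0$. The lengths at $p_0$ are distinct and
$\tilde\ell_{\alpha_i}$ is continuous, so
$\tilde\ell_{\alpha_i}=\ell_{\gamma(\alpha_i)}$ on $V$ near $p_0$. For small
$\varrho$, the map $\cF$ is therefore the restriction to $Y$ of the $C^1$ map
\[
(\ell^h_{\alpha_1},\dots,\ell^h_{\alpha_{2n}})^{-1}\circ
(\ell_{\gamma(\alpha_1)},\dots,\ell_{\gamma(\alpha_{2n})}).
\]
It follows that every $\tilde\ell_\alpha$ is $C^1$ on each segment of our
paths. Passing from one function $\ell_\gamma$ to another at a transversal
crossing would create a corner, and the ends of the segments lie on no wall. So
no such passage occurs, and \eqref{marked} holds.
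\end{proof}

It remains to separate the source variable from the receiver variable.

\begin{lemma}\label{product}
Possibly after exchanging the two marked points of $N$, there are distance
preserving maps $\Phi:\cS\to(\widehat N,h)$ and $\Psi:\cR\to(\widehat N,h)$
with $\cF(s,r)=(\Phi(s),\Psi(r))$ for all $(s,r)\in Z$.
\end{lemma}

\begin{proof}
The directions of the regular segments from $p_0$ span the tangent space. Let
$T$ be the transpose of $d\cF(p_0)$. Differentiating \eqref{marked} gives
$T\,d\ell^h_\alpha(q_0)=d\ell_{\gamma(\alpha)}(p_0)$ for all $\alpha$. By (G3),
$T$ maps the product of the two unit cospheres at $q_0$ onto that at $p_0$.

Write $T=(T_{ij})$ in $n\times n$ blocks. Then $|T_{i1}v\pm T_{i2}w|=1$ for all
unit covectors $v,w$. So $T_{i1}$ and $T_{i2}$ have orthogonal ranges, and each
is a multiple of an isometry. Hence one of them is zero and the other is an
isometry. As $T$ is onto, it is block diagonal or block anti-diagonal.
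Exchanging the marked points, and replacing $\alpha$ by $\alpha^{-1}$, reduces
the second case to the first. Thus $T(v,w)=(T_1v,T_2w)$ with isometries $T_1$
and $T_2$.

Given $v$ and $w$, choose a sequence $\alpha_j$ as in (G3), and pass to the
limit in \eqref{marked}. For $(s,r)\in Z$ and $(x,y)=\cF(s,r)$, this gives
\[
b^h_v(x)+b^h_w(y)=b_{T_1v}(s)+b_{T_2w}(r).
\]
Let $(s',r')\in Z$ be another point, with image $(x',y')$. We subtract the two
identities, fix $w$, and take the oscillation of both sides in $v$. By (G3),
$d_h(x,x')=d(s,s')$. In the same way $d_h(y,y')=d(r,r')$. So $x$ depends only
on $s$, and $y$ only on $r$, and both maps preserve distances. By Lemma
\ref{paths}(i), they are defined on all of $\cS$ and $\cR$.
\end{proof}

A distance preserving map between open subsets of Riemannian manifolds of the
same dimension is linear in normal coordinates. Thus $\Phi$ and $\Psi$ are
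Riemannian isometries of class $C^4$ onto open sets. The balls $\cS$ and $\cR$
are small, so we may regard them as subsets of $M$, and the maps as maps into
$N$. For each $\lambda$, consider the function
\[
D(s,r)=E^M_\lambda(s,r)-E^{(N,h)}_\lambda(\Phi(s),\Psi(r)).
\]
It solves the elliptic equation $(\Delta_s+\Delta_r+2\lambda)D=0$ on
$\cS\times\cR$, so it is smooth. By \eqref{match} and Lemmas \ref{const} and
\ref{product}, it vanishes on $Z$. This set has positive measure, and $D$
vanishes to infinite order at its density points. By strong unique continuation
\cite{Aronszajn}, $D=0$.

The geodesic flow of $M$ is ergodic \cite{Anosov}, and $h$ is of class $C^5$.
Proposition \ref{open} now gives an isometry of $M$ onto $(N,h)$ that extends
$\Phi$ and $\Psi$. Since $p_0\in Z$, it maps the pair $p_0$ to the pair $q_0$.
Hence $\dis(p_0,\xi_{p_0})=0$, which contradicts \eqref{match}. The proof of
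Theorem \ref{main} is complete.

\end{document}
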